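\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Poisson Statistics for Sums of Eigenvalues]{Poisson Statistics for Sums of Eigenvalues of Wigner Matrices and for Random Free Fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_1,\ldots,\lambda_n$ be the eigenvalues of a real or complex Wigner matrix whose entries have bounded moments and bounded Fisher information. We prove that the $\binom nk$ sums
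$$ \sum_{i\in S}\lambda_i, \qquad \#S=k, $$
have Poisson level spacings as $n\to\infty$ whenever $2\le k\le n-2$, whether $k$ is fixed or grows with $n$. These sums are the energy levels of $k$ free fermions. The result confirms the Berry--Tabor prediction for this model and the random matrix case of a conjecture of Riddell and Pagliaroli. We reach the same conclusion for the quadratic Sachdev--Ye--Kitaev model.
\end{abstract}

\maketitle

\section{Introduction}

We study the energy levels of two standard models of non-interacting fermions with random couplings.

\subsection{Wigner Random Matrices}

\begin{definition}[Wigner matrix]
A Wigner matrix is a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix $M_n=n^{-1/2}(w_{ij})_{i,j=1}^n$ in which
\begin{enumerate}[(i)]
\item the entries $w_{ij}$, $i\le j$, are independent and centered;
\item $\E|w_{ij}|^2=1$ for $i<j$, and if $\beta=2$ the real and imaginary parts of these entries are independent with variance $1/2$;
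\item the diagonal entries share a positive variance that does not depend on $n$.
\end{enumerate}
The law of $w_{ij}$ may depend on $i$, $j$ and $n$.
\end{definition}

\begin{definition}[Condition {\bf F}]
A sequence of Wigner matrices satisfies condition {\bf F} if $\sup_{n,i,j}\E|w_{ij}|^p<\infty$ for every $p$, and each independent real component of the entries has a density $f$ with $\sqrt f\in H^1(\R)$ and $\int|(\sqrt f)'|^2\le C$, for a single constant $C$.
\end{definition}

\begin{remark}
The second requirement is a bound on the Fisher information. It holds for the GOE and the GUE, and whenever the entries contain an independent Gaussian summand of fixed variance.
\end{remark}

Let $\lambda=(\lambda_1,\ldots,\lambda_n)$ list the eigenvalues of $M_n$ in increasing order. A system of $k$ free fermions with one-particle Hamiltonian $M_n$ has the energy levels $E_S:=\sum_{i\in S}\lambda_i$, where $S$ runs over the $k$-element subsets of $[n]:=\{1,\ldots,n\}$. We standardize them by
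\begin{equation}\label{eq:levels}
x_S:=\alpha\Big(E_S-\frac kn\tr M_n\Big),\qquad \alpha:=\sqrt{\frac{n}{k(n-k)}}.
\end{equation}

\subsection{Gaussian Quadratic Hamiltonians}

Let $\Gamma_1,\ldots,\Gamma_{2n}$ be Hermitian $2^n\times2^n$ matrices with $\Gamma_a\Gamma_b+\Gamma_b\Gamma_a=2\delta_{ab}$.

\begin{definition}[Gaussian quadratic Hamiltonian]
A Gaussian quadratic Hamiltonian is $H_n=i\sum_{a<b}A_{ab}\Gamma_a\Gamma_b$, where the real antisymmetric $2n\times 2n$ matrix $A$ is of one of the following two types.
\begin{enumerate}[(i)]
\item ($\beta=2$) The entries $A_{ab}$, $a<b$, are independent $N(0,\frac1{2n})$ variables.
\item ($\beta=1$) $A=\left(\begin{smallmatrix}0&X\\-X^{T}&0\end{smallmatrix}\right)$, where $X$ is $n\times n$ with independent $N(0,\frac1n)$ entries.
\end{enumerate}
\end{definition}

Type (i) is the quadratic Sachdev--Ye--Kitaev model. Type (ii) is a quadratic form in Fermi operators with real Gaussian coefficients; see \cite[Section 6]{CMM}. If $iA$ has eigenvalues $\pm\omega_j$, with $0\le\omega_1\le\cdots\le\omega_n$, then the eigenvalues of $H_n$ are the $2^n$ sums $\pm\omega_1\pm\cdots\pm\omega_n$.

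\subsection{Known Results}

Let $\rho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$ be the semicircle density, and let $\psi_1,\psi_2,\ldots$ be independent with density $\rho$. We use two facts about the one-particle spectrum. Define $\gamma_j$ by $\int_{-2}^{\gamma_j}\rho=j/n$.

\begin{theorem}[Rigidity; \cite{EYY}, {\cite[Section 3.1]{BEYY}}]\label{thm:rigidity}
Assume condition {\bf F} and fix $\eps>0$. With overwhelming probability, $|\lambda_j-\gamma_j|\le n^{-2/3+\eps}\min\{j,n+1-j\}^{-1/3}$ for all $j$.
\end{theorem}

\begin{theorem}[Bulk universality; {\cite[Theorem 2.2]{BEYY}}]\label{thm:univ}
Assume condition {\bf F}. For $r\ge1$ and continuous, compactly supported $f:\R^r\to\R$,
$$ \E\sum_{i_1,\ldots,i_r\text{ distinct}}f\big(n\rho(E)(\lambda_{i_1}-E),\ldots,n\rho(E)(\lambda_{i_r}-E)\big)\longrightarrow\int f\,\rho^{(r)}_\beta $$
uniformly for $E$ in compact subsets of $(-2,2)$. Here $\rho_\beta^{(r)}$ is the limiting bulk correlation function of the GOE or GUE.
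\end{theorem}

The cited papers normalize the variances in each row to sum to one. This multiplies $M_n$ by $1+O(1/n)$ and affects neither statement. The explicit determinantal and Pfaffian formulas \cite{M} show that $\rho_\beta^{(1)}=1$, that each $\rho^{(r)}_\beta$ is bounded, and that
\begin{equation}\label{eq:cluster}
\rho_\beta^{(r)}(u_1,\ldots,u_r)\to1\quad\text{as}\quad\min_{i\ne j}|u_i-u_j|\to\infty.
\end{equation}

For a uniformly random $S$, the level $E_S$ is a partial linear eigenvalue statistic in the sense of O'Rourke and Soshnikov \cite{OS}. Their idea is that the spectrum is rigid enough to be treated as a fixed population, so that the fluctuations come from sampling without replacement. This identifies the global density of the levels \eqref{eq:levels}. It is the density $g_k$ of $k^{-1/2}(\psi_1+\cdots+\psi_k)$ when $k$ is fixed, and the standard normal density $\phi$ when $\min\{k,n-k\}\to\infty$. Cunden, Maltsev and Mezzadri \cite{CMM} proved that the density is Gaussian for a wide class of quadratic Hamiltonians.

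The local statistics are more delicate. Free fermions are integrable, so the conjecture of Berry and Tabor \cite{BT} predicts Poisson spacings, even though the $\lambda_i$ repel each other. Physical arguments for this appear in \cite{BRW}, and numerical evidence in \cite{CMM}. Riddell and Pagliaroli \cite{RP} observed Poisson spacings numerically for sums of a few eigenvalues of the GOE, the GUE and a chaotic spin chain, and conjectured them for every $k>1$. One obstacle is that up to $2^n$ levels are built from $n$ strongly dependent variables. The levels therefore obey many exact linear relations, and their spectral form factor differs from that of independent points \cite{LVG,MMF}.

The closest theorems that we know rely on independence. Poisson statistics for the sums $\sum\pm y_i$ with independent $y_i$ form the local random energy model conjecture, proved by Borgs, Chayes, Mertens and Nair \cite{BCMN}; see also Bovier and Kurkova \cite{BK}. Tkocz, Smaczy\'nski, Ku\'s, Zeitouni and \.Zyczkowski \cite{T} obtained Poisson statistics for the tensor product of two independent Haar unitary matrices. We know of no earlier proof for the levels $E_S$, even for the GUE with $k=2$.

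\subsection{Main Results}

\begin{definition}[Poisson spacings]
Let $x_1\le\cdots\le x_N$ be random numbers, where $N=N(n)\to\infty$. Let $g$ be a probability density with distribution function $G$, and put $\xi_j:=N(G(x_{j+1})-G(x_j))$. The numbers have \emph{Poisson spacings with respect to $g$} if, for every $m\ge1$ and every bounded continuous $f:\R^m\to\R$,
$$ \frac1N\sum_{j=1}^{N-m}f(\xi_j,\ldots,\xi_{j+m-1})\longrightarrow\int_{[0,\infty)^m}f(u)\,e^{-u_1-\cdots-u_m}\,du $$
in probability as $n\to\infty$.
\end{definition}

The property thus describes a single typical matrix, with no average over the ensemble.

\begin{theorem}\label{thm:fixed}
Let $\{M_n\}$ be Wigner matrices satisfying condition {\bf F}, and fix $k\ge2$. Then the $\binom nk$ levels \eqref{eq:levels} have Poisson spacings with respect to $g_k$.
\end{theorem}

\begin{theorem}\label{thm:growing}
Let $\{M_n\}$ be Wigner matrices satisfying condition {\bf F}, and let $\min\{k,n-k\}\to\infty$. Then the $\binom nk$ levels \eqref{eq:levels} have Poisson spacings with respect to $\phi$. So do the $2^n$ numbers $n^{-1/2}(2E_S-\tr M_n)$, $S\subset[n]$.
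\end{theorem}

Numerical studies often use ratios of consecutive gaps, which need no unfolding.

\begin{corollary}\label{cor:ratio}
Assume condition {\bf F}, and let $k=k(n)$ be any sequence with $2\le k\le n-2$. Let $b_1,b_2,\ldots$ be the consecutive gaps between the sums $E_S$, $\#S=k$. Then the empirical distribution of the ratios $\min\{b_j,b_{j+1}\}/\max\{b_j,b_{j+1}\}$ converges weakly in probability to the law with density $2(1+r)^{-2}$ on $[0,1]$. In particular, their average tends to $2\log2-1$.
\end{corollary}

\begin{remark}
The range of $k$ is sharp, since $k=1$ and $k=n-1$ give back the Wigner--Dyson statistics. Our proofs need densities and do not cover discrete entries. They also say nothing about the deterministic spin chains in \cite{RP}.
\end{remark}

For the second model the result is as follows.

\begin{theorem}\label{thm:syk}
Let $H_n$ be a Gaussian quadratic Hamiltonian of either type. Then the $2^n$ eigenvalues of $n^{-1/2}H_n$ have Poisson spacings with respect to $\phi$.
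\end{theorem}

\subsection{Notation and Overview}

All asymptotics refer to $n\to\infty$, and the positive constants $C,c$ may change from line to line. An event has overwhelming probability if its complement has probability $O(n^{-C})$ for each $C$. We write $\dtv$ for the total variation distance between laws, $\hat\mu(s)=\int e^{isx}d\mu(x)$, and $h_\sigma(x)=\sigma^{-1}h(x/\sigma)$. For $y\in\R^n$, let $\mu_y:=\frac1n\sum_i\delta_{y_i}$, and let $R(y)$ be the largest number of coordinates of $y$ in a closed interval of length $1/n$. The coordinate vectors are $\mathbf e_a$, and $Z$ is a standard Gaussian vector in $\R^n$, independent of everything else.

Following \cite{OS}, we freeze the spectrum and view $E_S$ as a sum sampled without replacement. We sharpen the resulting limit theorem to a local one at the scale $\sigma=n^{-7/4}$. At this scale the spectrum is no longer rigid: adding $\sigma Z$ to $\lambda$ barely changes its law. Yet $\sigma$ is still much larger than the spacing of the levels, which is $O(n^{-2})$ for $2\le k\le n-2$. So sampling controls the scales above $\sigma$, and independent noise controls those below.

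Section \ref{sec:wigner} deduces Theorems \ref{thm:fixed} and \ref{thm:growing} from four auxiliary results, which are proved in the appendices. Section \ref{sec:syk} proves Theorem \ref{thm:syk}.

\section{Proof of Theorems \ref{thm:fixed} and \ref{thm:growing}}\label{sec:wigner}

Let $\V$ be one of the following families of unit vectors, and put $N:=\#\V$:
$$ \V_{n,k}:=\Big\{v_S:=\alpha\Big(\one_S-\frac kn\one\Big):\#S=k\Big\},\qquad \V_n:=\{\pm n^{-1/2}\}^n. $$
The numbers in Theorems \ref{thm:fixed} and \ref{thm:growing} are $\langle v,\lambda\rangle$, $v\in\V$. Since $v_{S^c}=-v_S$ and the limiting densities are even, we assume from now on that $2\le k\le n/2$. Then $1/k\le\alpha^2\le2/k$.

We call $\V$ \emph{small} if $\V=\V_{n,k}$ with $k\le\log^2n$, and \emph{large} otherwise. Convergence in probability can be checked along subsequences. We may therefore assume that $\V$ is small for all $n$ or large for all $n$, and that any countable list of limits in probability holds almost surely.

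For $y\in\R^n$, let $\nu_y:=N^{-1}\sum_{v\in\V}\delta_{\langle v,y\rangle}$. The local limit theorem that we need reads
\begin{equation}\label{eq:llt}
\|h_\sigma*\nu_y-g\|_1\to0\quad\text{in probability, for every probability density }h.
\end{equation}

\begin{lemma}[Poisson criterion]\label{lem:poisson}
Let $y$ be a random vector in $\R^n$, let $n^{-C}\le\sigma=o(1)$, and let $g$ be a continuous probability density. Assume \eqref{eq:llt} and $\dtv(y,y+\sigma Z)\to0$. If $\V$ is small, assume also that $\sigma=n^{-7/4}$ and $\Prob(R(y)\le n^{1/10})\to1$. Then the numbers $\langle v,y\rangle$, $v\in\V$, have Poisson spacings with respect to $g$.
\end{lemma}

For large families, \eqref{eq:llt} follows from two properties of $y$. The first is that
\begin{equation}\label{eq:global}
\Prob(\|y\|_\infty\le3)\to1\quad\text{and}\quad\mu_y\to\rho\text{ weakly in probability}.
\end{equation}
The second is that, for all $\delta,L>0$, there is $c>0$ with
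\begin{equation}\label{eq:nonlattice}
\Prob\Big(\sup_{\delta\le|s|\le L/\sigma}|\hat\mu_y(s)|\le1-c\Big)\to1.
\end{equation}
Under \eqref{eq:global}, the mean and variance of $\mu_y$ tend to $0$ and $1$. Taylor's formula then gives $\delta_0>0$ such that, with probability $1-o(1)$,
\begin{equation}\label{eq:taylor}
|\hat\mu_y(s)|\le1-s^2/4\qquad(|s|\le\delta_0).
\end{equation}

\begin{lemma}[Local limit theorem for large samples]\label{lem:sampling}
Let $\V$ be large and $n^{-C}\le\sigma=o(1)$. Then \eqref{eq:global} and \eqref{eq:nonlattice} imply \eqref{eq:llt} with $g=\phi$.
\end{lemma}

By Theorem \ref{thm:rigidity}, $y=\lambda$ satisfies \eqref{eq:global}, and for each $\eps>0$
\begin{equation}\label{eq:R}
R(\lambda)\le n^\eps\quad\text{with overwhelming probability}.
\end{equation}
The next two theorems supply the remaining information about Wigner matrices.

\begin{theorem}[Stability under small shifts]\label{thm:shift}
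Assume condition {\bf F}. Then
\begin{enumerate}[(i)]
\item $\dtv(\lambda,\lambda+n^{-7/4}Z)\to0$;
\item $\frac1n\sum_{a=1}^n\dtv(\lambda,\lambda+u\mathbf e_a)\to0$ for every deterministic sequence $u=o(1/n)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Local law for two particles]\label{thm:two}
Assume condition {\bf F}, and let $n^{-7/4}\le\tau\le n^{-3/2}$. For every probability density $h$,
$$ \|h_\tau*\mu_\lambda*\mu_\lambda-\rho*\rho\|_1\to0\quad\text{in probability}. $$
\end{theorem}

Granting these four results, we finish the proofs. Set $\sigma=n^{-7/4}$. By Lemma \ref{lem:poisson}, Theorem \ref{thm:shift}(i) and \eqref{eq:R}, only \eqref{eq:llt} remains to be checked.

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
The first step applies to every small $\V$. Condition on $\lambda$, and put $\bar\lambda=\frac1n\sum_i\lambda_i$ and $\tau=\sigma/\alpha\in[n^{-7/4},n^{-3/2}]$. Then $h_\sigma*\nu_\lambda$ is the law of $\alpha(E_S-k\bar\lambda+\tau T)$, where $S$ is uniform and $T$ is independent with density $h$.

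At a cost of $k^2/n$ in total variation, we replace $E_S$ by $Y_1+\cdots+Y_k$, where the $Y_j$ are independent with law $\mu_\lambda$. By Theorem \ref{thm:two}, at a further cost of $o(1)$ we replace $Y_1+Y_2+\tau T$ by $\psi_1+\psi_2$. The resulting law has characteristic function
\begin{equation}\label{eq:cf}
\Phi_n(t)=e^{-it\alpha k\bar\lambda}\,\hat\rho(\alpha t)^2\,\hat\mu_\lambda(\alpha t)^{k-2}.
\end{equation}
By Fourier inversion and Scheff\'e's lemma, \eqref{eq:llt} holds once $\Phi_n\to\hat g$ in $L^1(\R)$.

For fixed $k$, \eqref{eq:global} gives $\Phi_n(t)\to\hat\rho(t/\sqrt k)^k=\hat g_k(t)$. Since $|\hat\rho(s)|\le C(1+|s|)^{-3/2}$, dominated convergence applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growing}]
Take Fourier transforms in Theorem \ref{thm:two}, with $h=\phi$ and $\tau=\sigma$. Uniformly in $s$,
$$ |\hat\mu_\lambda(s)|^2e^{-\sigma^2s^2/2}\le|\hat\rho(s)|^2+o(1). $$
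For $\delta\le|s|\le\sigma^{-1/2}$ this bounds $|\hat\mu_\lambda(s)|$ by $\sup_{|s|\ge\delta}|\hat\rho(s)|+o(1)$, and this supremum is less than $1$. For $\sigma^{-1/2}\le|s|\le L/\sigma$ it gives $\hat\mu_\lambda(s)=o(1)$. Thus \eqref{eq:nonlattice} holds, and Lemma \ref{lem:sampling} settles the case of large $\V$, which includes $\V_n$.

Now let $\V$ be small with $k\to\infty$, and return to \eqref{eq:cf}. The central limit theorem gives $\Phi_n(t)\to e^{-t^2/2}$. For $|\alpha t|\le\delta_0$, \eqref{eq:taylor} gives $|\Phi_n(t)|\le e^{-t^2/8}$. Splitting the rest of the line at $|\alpha t|=1/\sigma$, we find
$$ \int_{|\alpha t|>\delta_0}|\Phi_n(t)|\,dt\le C\sqrt k\,\big((1-c)^{k-2}+\sigma^2\big)\to0. $$
Hence $\Phi_n\to\hat\phi$ in $L^1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ratio}]
After passing to complements and to a subsequence, one of the two theorems applies. Its density $g$ is uniformly continuous, and $\nu_\lambda\to g$ weakly by \eqref{eq:llt}. Given $\eps>0$, there are therefore $c,K>0$ such that, with probability $1-o(1)$, all but $\eps N$ indices $j$ satisfy $g(x_j)\ge c$ and $\xi_j+\xi_{j+1}\le K$. For those indices $x_{j+2}-x_j=O(1/N)$, so $b_j/b_{j+1}=(1+o(1))\xi_j/\xi_{j+1}$. Finally, the ratio of the smaller to the larger of two independent standard exponential variables has density $2(1+r)^{-2}$.
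\end{proof}

\section{Proof of Theorem \ref{thm:syk}}\label{sec:syk}

Let $y$ be obtained from $(\omega_1,\ldots,\omega_n)$ by a uniform permutation and independent uniform signs. The eigenvalues of $n^{-1/2}H_n$ are $\langle v,y\rangle$, $v\in\V_n$. It is classical (see \cite{Fo,M}) that $y$ satisfies \eqref{eq:global} and has the density
$$ p_\beta(y)=c_{n,\beta}\prod_{i<j}|y_i^2-y_j^2|^\beta\,e^{-\beta n|y|^2/2},\qquad y\in\R^n. $$
Also $\E|y|^2=\E\sum_{a<b}A_{ab}^2\le n$. Take $\sigma=n^{-4}$. By Lemmas \ref{lem:poisson} and \ref{lem:sampling}, it is enough to prove $\dtv(y,y+\sigma Z)\to0$ and \eqref{eq:nonlattice}.

For the first, integrate the derivative of $p_\beta$ along the constant vector $(0,1,\ldots,n-1)$ over $\{0<\omega_1<\cdots<\omega_n\}$. The integral is zero, because this vector is tangent to the face $\omega_1=0$ and $p_\beta$ vanishes on the other faces. Hence
$$ \E\sum_{i<j}\Big(\frac{j-i}{\omega_j-\omega_i}+\frac{i+j-2}{\omega_i+\omega_j}\Big)=n\,\E\sum_j(j-1)\omega_j\le n^3. $$
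Since $|y_i\pm y_j|\ge\big||y_i|-|y_j|\big|$, it follows that $\sum_i\|\partial_ip_\beta\|_1\le\beta(4n^3+n^2)$. Therefore
$$ \dtv(y,y+\sigma Z)\le\sigma\sum_i\|\partial_ip_\beta\|_1=O(1/n). $$

For \eqref{eq:nonlattice}, we first bound the density. Let $\mathfrak h_m$ be the orthonormal Hermite functions, and put $f_j(x)=n^{1/4}\mathfrak h_{2j}(\sqrt n\,x)$ for $0\le j<n$. Then $p_2(y)=\frac1{n!}\det(f_j(y_i))^2$. Mehler's formula gives $\sum_mr^m\mathfrak h_m(x)^2\le(\pi(1-r^2))^{-1/2}$ for $0<r<1$. Choosing $r=1-\frac1{2n}$, we get $\sum_jf_j(x)^2\le Cn$. By Hadamard's inequality, $p_2\le(Cn)^n/n!\le C_0^n$. Moreover $p_1=\sqrt{p_2}/\int\sqrt{p_2}$ and $\int\sqrt{p_2}\ge C_0^{-n/2}$, so $p_1\le C_0^n$ as well.

Fix $\delta>0$ and a small $\eps>0$. Take a grid of mesh $\eps/4$ in $\{\delta\le|s|\le n^5\}\times[0,2\pi]$. Suppose that $\|y\|_\infty\le3$ and that $|\hat\mu_y|\ge1-\eps$ somewhere in this range of $s$. Then $\frac1n\sum_i\cos(sy_i-\theta)\ge1-2\eps$ at some grid point $(s,\theta)$. So at least half of the $y_i$ lie in
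$$ B=\{x\in[-3,3]:\cos(sx-\theta)\ge1-4\eps\}, $$
a set of measure $O_\delta(\sqrt\eps)$. For a given grid point this event has probability at most $(12C_0)^n|B|^{n/2}$, which is below $e^{-n}$ if $\eps=\eps(\delta)$ is small. A union bound over the $O(n^5)$ grid points gives \eqref{eq:nonlattice}. \qed

\appendix

\section{Proof of Theorem \ref{thm:shift}}

Comparison with a Gaussian perturbation in total variation is familiar from \cite{EPRSY}. Here we perturb the eigenvalues directly, which requires control of the Vandermonde factor.

Equip the symmetric or Hermitian matrices with the Hilbert--Schmidt norm, and let $f$ be the density of $M_n$. There are at most $n^2$ independent coordinates, each on the scale $n^{-1/2}$, so condition {\bf F} gives $\int|\nabla\sqrt f|^2\le Cn^3$. Put $\tilde F(B)=(\int f(UBU^*)\,dU)^{1/2}$, where $dU$ is Haar probability measure on the orthogonal or unitary group. By Cauchy--Schwarz, $\int|\nabla\tilde F|^2\le\int|\nabla\sqrt f|^2$.

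Conjugation preserves eigenvalues. By Weyl's integration formula, $\lambda$ therefore has a density $F^2\Delta$ on $\Omega=\{\lambda_1<\cdots<\lambda_n\}$, where $F\ge0$,
\begin{equation}\label{eq:fisher}
\Delta(\lambda)=\prod_{i<j}(\lambda_j-\lambda_i)^\beta,\qquad\int_\Omega|\nabla F|^2\Delta\le Cn^3.
\end{equation}
The function $\tilde F$ is an $H^1$ limit of smooth, compactly supported, conjugation invariant functions. In the integral inequalities below we may thus compute as if $F$ were smooth up to the boundary and compactly supported.

\begin{lemma}\label{lem:translate}
Let $v\in\R^n$ and $0<\eps<1$. Let $\mathcal G_v$ be the set of $x\in\Omega$ such that $x+\theta v\in\Omega$ and $|\log\Delta(x+\theta v)-\log\Delta(x)|\le\eps$ for all $\theta\in[0,1]$. Then
$$ \dtv(\lambda,\lambda+v)\le\eps+\Prob(\lambda\notin\mathcal G_v)+4\Big(\int_\Omega|v\cdot\nabla F|^2\Delta\Big)^{1/2}. $$
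\end{lemma}

\begin{proof}
With $p=F^2\Delta\one_\Omega$, the distance equals $\int(p(x)-p(x+v))_+dx$. The complement of $\mathcal G_v$ contributes at most $\Prob(\lambda\notin\mathcal G_v)$. On $\mathcal G_v$ the integrand is at most
$$ \big(F(x)^2-e^{-\eps}F(x+v)^2\big)_+\Delta(x)\le\eps p(x)+2F(x)|F(x)-F(x+v)|\Delta(x). $$
Now apply Cauchy--Schwarz, noting that on $\mathcal G_v$
$$ |F(x)-F(x+v)|^2\Delta(x)\le e^\eps\int_0^1(|v\cdot\nabla F|^2\Delta)(x+\theta v)\,d\theta. $$
This gives the last term.
\end{proof}

We also need a weak form of level repulsion. Sharper estimates are known under other smoothness hypotheses \cite{ESY}; we derive ours from \eqref{eq:fisher}.

\begin{lemma}\label{lem:gaps}
With probability $1-o(1)$, $Q:=\sum_{i\ne j}(\lambda_i-\lambda_j)^{-2}\le n^{17/5}$.
\end{lemma}

\begin{proof}
Write $R=R(\lambda)$, $d_i=n(\lambda_{i+1}-\lambda_i)$ and $a_i=\max\{d_i,1/n\}^{-1/2}$. Define a bounded Lipschitz vector field $V=\sum_{i<n}V^{(i)}$ on $\Omega$ by
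$$ V_j^{(i)}=a_i\big(1-n(\lambda_j-\lambda_{i+1})\big)_+\one_{\{j>i\}}. $$
For each $i$ at most $R$ indices $j$ give a nonzero value, and for each $j$ at most $R$ indices $i$ do. Hence $|V|^2\le R^2\sum_ia_i^2$ and
$$ \operatorname{div}V^{(i)}\ge-\tfrac n2a_i^3-nRa_i, $$
where the first term comes from $j=i+1$. Next consider
$$ V^{(i)}\cdot\nabla\log\Delta=\beta\sum_{j<l}\frac{V_l^{(i)}-V_j^{(i)}}{\lambda_l-\lambda_j}. $$
The terms with $j\le i$ are nonnegative, and the one with $(j,l)=(i,i+1)$ equals $na_i/d_i\ge na_i^3$. A term with $i<j<l$ is at least $-a_i\min\{n,(\lambda_l-\lambda_j)^{-1}\}$, and it vanishes for all but $R$ values of $j$. Since $\lambda_{j+m}-\lambda_j\ge\lfloor m/R\rfloor/n$, these terms add up to at least $-CnR^2a_i\log n$.

As $\Delta$ vanishes on $\partial\Omega$, we have $\int_\Omega\operatorname{div}(VF^2\Delta)=0$. Using $\beta\ge1$ and \eqref{eq:fisher}, we obtain
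$$ \frac n2\,\E\sum_ia_i^3\le Cn\log n\;\E\Big[R^2\sum_ia_i\Big]+Cn^{3/2}\Big(\E\Big[R^2\sum_ia_i^2\Big]\Big)^{1/2}. $$
Let $m_3=\frac1n\E\sum_ia_i^3$ and $\eps=1/200$. We always have $a_i\le\sqrt n$ and $R\le n$. So \eqref{eq:R} and Jensen's inequality give $m_3\le Cn^{2\eps}(\log n)m_3^{1/3}+1$, and hence $m_3\le n^{4\eps}$ for large $n$.

By Markov's inequality, $\sum_ia_i^3\le n^{1+5\eps}$ with probability $1-o(1)$. On this event every $d_i$ exceeds $1/n$, since otherwise $a_i^3=n^{3/2}$. Thus $\sum_id_i^{-2}\le(\sum_ia_i^3)^{4/3}\le n^{41/30}$. By convexity,
$$ (d_i+\cdots+d_{i+m-1})^{-2}\le m^{-3}(d_i^{-2}+\cdots+d_{i+m-1}^{-2}). $$
Summing over $i$ and $m$ yields $Q\le Cn^2\sum_id_i^{-2}\le Cn^{101/30}$, and $101/30<17/5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shift}]
(i) Let $\sigma=n^{-7/4}$ and $t_{ij}=\sigma(Z_j-Z_i)/(\lambda_j-\lambda_i)$. We have the identity $\sum_i(\sum_{j\ne i}(\lambda_i-\lambda_j)^{-1})^2=Q$, because the cross terms cancel for each triple of indices. Consequently
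$$ \E_Z\sum_{i<j}t_{ij}^2=\E_Z\Big(\sum_{i<j}t_{ij}\Big)^2=\sigma^2Q, $$
which tends to zero in probability by Lemma \ref{lem:gaps}. If all $|t_{ij}|\le1/2$, then the segment from $\lambda$ to $\lambda+\sigma Z$ lies in $\Omega$, and $\log\Delta$ changes along it by at most $\beta(|\sum t_{ij}|+\sum t_{ij}^2)$. So $\Prob(\lambda\notin\mathcal G_{\sigma Z})\to0$ for each $\eps$. Also $\E_Z\int|\sigma Z\cdot\nabla F|^2\Delta\le C\sigma^2n^3\to0$. Average Lemma \ref{lem:translate} over $v=\sigma Z$ and let $\eps\to0$.

(ii) By \eqref{eq:fisher}, the last term in Lemma \ref{lem:translate}, averaged over $v=u\mathbf e_a$, is $O(n|u|)=o(1)$. It remains to show that $\frac1n\sum_a\Prob(\lambda\notin\mathcal G_{u\mathbf e_a})\to0$ for each $\eps$.

Fix $0<c<1$ and $K>0$. Call $a$ \emph{isolated} if no other eigenvalue lies within $2c/n$ of $\lambda_a$. Cover a compact interval $J\subset(-2,2)$ by $O(n)$ intervals of length $1/n$, and apply Theorem \ref{thm:univ} with $r=2$. The expected proportion of indices that are not isolated is then at most $Cc+\int_{J^c}\rho+o(1)$, with $C$ absolute.

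Let $m(x)=\frac1n\sum_j(x-\lambda_j)^{-1}$. Call an isolated $a$ \emph{good} if each of the two intervals $\lambda_a\pm[\frac c{2n},\frac cn]$ contains a point at which $|m|\le K$. Boole's identity (see \cite{L}) states that $\{|m|>K\}$ has Lebesgue measure $2/K$. The intervals attached to isolated indices are disjoint, so at most $4n/(cK)$ isolated indices fail to be good.

Let $a$ be good. The function $m_a(x)=\frac1n\sum_{j\ne a}(x-\lambda_j)^{-1}$ is decreasing on $|x-\lambda_a|\le c/n$, and $|m_a|\le K+2/c$ at a point of each of the two intervals. Hence the same bound holds for $|x-\lambda_a|\le c/(2n)$. It follows that
$$ \frac{d}{d\theta}\log\Delta(\lambda+\theta u\mathbf e_a)=\beta nu\,m_a(\lambda_a+\theta u)=o(1) $$
uniformly for $\theta\in[0,1]$, so $\lambda\in\mathcal G_{u\mathbf e_a}$ for large $n$. Finally let $K\to\infty$, then $c\to0$ and $J\uparrow(-2,2)$.
\end{proof}

\section{Proof of Theorem \ref{thm:two}}

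Universality takes us slightly below the scale $1/n$. Theorem \ref{thm:shift}(ii) then takes us down to $\tau$.

\begin{lemma}\label{lem:micro}
Let $\chi$ be a continuous, compactly supported probability density, and let $f_n=\chi_{1/n}*\mu_\lambda$. Then $\|f_n*f_n-\rho*\rho\|_1\to0$ in probability.
\end{lemma}

\begin{proof}
Fix a compact interval $J\subset(-2,2)$ and put $w=(f_n-\rho)\one_J$. Since $f_n(x)=\sum_i\chi(n(x-\lambda_i))$, Theorem \ref{thm:univ} with $r\le4$ gives $\sup_x\E w(x)^4=O(1)$. We claim that $\E\|\hat w\|_\infty\to0$, and prove this by van der Corput's differencing.

For fixed $L$, let $w_E(x)=w(E+x/n)\one_{[0,L]}(x)$. For large $n$,
$$ \hat w(s)=\int_{-3}^3e^{isE}L^{-1}\hat w_E(s/n)\,dE. $$
The function $|\hat w_E|^2$ is the Fourier transform of the autocorrelation of $w_E$, which is supported in $[-L,L]$. By Cauchy--Schwarz,
$$ \|L^{-1}\hat w_E\|_\infty^4\le U(E):=\frac2{L^3}\iiint w_E(x)w_E(x+t)w_E(x')w_E(x'+t)\,dx\,dx'\,dt. $$
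Thus $\E\|\hat w\|_\infty\le\int_{-3}^3(\E U(E))^{1/4}dE$, and $\E U(E)$ is bounded uniformly in $E$ and $L$.

If $E\notin J$, then $U(E)=0$ for large $n$. Let $E$ be interior to $J$, and let $x_1,\ldots,x_4$ be at mutual distances at least $\ell$, where $\ell$ exceeds the diameter of the support of $\chi$. By Theorem \ref{thm:univ} and \eqref{eq:cluster}, for each $I\subset\{1,2,3,4\}$,
$$ \lim_{n\to\infty}\E\prod_{j\in I}f_n(E+x_j/n)=\rho(E)^{\#I}+o_{\ell\to\infty}(1). $$
Expanding the product, we get $\lim_n\E\prod_{j=1}^4w(E+x_j/n)=o_{\ell\to\infty}(1)$. In the integral defining $U(E)$, the region where two of the four points are within distance $\ell$ has volume $O(\ell L^2)$. Hence $\limsup_n\E U(E)\le C\ell/L+o_{\ell\to\infty}(1)$. Letting $L\to\infty$ and then $\ell\to\infty$ proves the claim, by bounded convergence.

By Plancherel's theorem, $\|w*w\|_2\le\|\hat w\|_\infty\|w\|_2$ and $\|w*\rho\|_2\le\|\hat w\|_\infty\|\rho\|_2$. Both bounds tend to zero in probability. These convolutions are supported in $[-4,4]$, so $(\rho+w)*(\rho+w)\to\rho*\rho$ in $L^1$. Finally $\|f_n-\rho-w\|_1\le2\int_{J^c}\rho+o(1)$ by \eqref{eq:global}, and we let $J\uparrow(-2,2)$.
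\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
By approximation in $L^1$, we may assume that $h$ is bounded and compactly supported. The support of $\chi$ in Lemma \ref{lem:micro} can be arbitrarily small. A diagonal argument therefore gives $\delta_n=o(1/n)$ and probability densities $\kappa_n$, supported in $[-\delta_n,\delta_n]$, such that
\begin{equation}\label{eq:kappa}
\|\kappa_n*\mu_\lambda*\mu_\lambda-\rho*\rho\|_1\to0\quad\text{in probability}.
\end{equation}
For $y\in\R^n$, let $D_y=h_\tau*\mu_y*\mu_y$. We will show that
\begin{equation}\label{eq:invariance}
\E\|D_\lambda-D_\lambda(\cdot-u)\|_1\to0\quad\text{for every sequence }|u|\le\delta_n.
\end{equation}
The convergence is then uniform in $|u|\le\delta_n$, so $\E\|D_\lambda-\kappa_n*D_\lambda\|_1\to0$. By \eqref{eq:kappa}, $\kappa_n*D_\lambda$ is close in $L^1$ to $h_\tau*\rho*\rho$, which tends to $\rho*\rho$. This gives the theorem.

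To prove \eqref{eq:invariance}, let $\Theta(x)=\max\{-1,\min\{x,1\}\}$ and
$$ K_y(z)=\int\Theta\big(D_y(x)-D_y(x-u)\big)h_\tau(x-z)\,dx, $$
so that $|K_y|\le1$. With $d(x)=D_\lambda(x)-D_\lambda(x-u)$, we have
$$ I:=\int\min\{d(x)^2,|d(x)|\}\,dx=\frac1{n^2}\sum_{a,b}\big[K_\lambda(\lambda_a+\lambda_b)-K_\lambda(\lambda_a+\lambda_b+u)\big]. $$

The function $K_\lambda$ hardly depends on any one eigenvalue. Indeed, for large $n$ the support of $h_\tau$ has diameter less than $1/n$. So at each $x$, moving $\lambda_a$ affects only $O(R(\lambda))$ terms of $D_\lambda(x)=n^{-2}\sum_{i,j}h_\tau(x-\lambda_i-\lambda_j)$. As $\Theta$ is $1$-Lipschitz,
$$ \|K_{\lambda+u\mathbf e_a}-K_\lambda\|_\infty\le2\|D_{\lambda+u\mathbf e_a}-D_\lambda\|_\infty\le\frac{CR(\lambda)}{n^2\tau}. $$
Up to this error, the term of $I$ with $a\ne b$ is the difference between the values of the bounded function $y\mapsto K_y(y_a+y_b)$ at $\lambda$ and at $\lambda+u\mathbf e_a$. Therefore
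$$ \E I\le\frac2n\sum_a\dtv(\lambda,\lambda+u\mathbf e_a)+\frac2n+Cn^{-1/4}\,\E R(\lambda)\to0 $$
by Theorem \ref{thm:shift}(ii) and \eqref{eq:R}. If $\|\lambda\|_\infty\le3$, then $d$ is supported in $[-7,7]$, and $\|d\|_1\le I+\sqrt{14I}$. Since $\|d\|_1\le2$ always, \eqref{eq:invariance} follows.
\end{proof}

\section{Proof of Lemma \ref{lem:sampling}}

We condition on $y$. The central limit theorem of Erd\H os and R\'enyi \cite{ER}, on which \cite{OS} also rests, gives the following. If the $y_i$ are uniformly bounded, the variance of $\mu_y$ tends to $1$, and $\min\{k,n-k\}\to\infty$, then $\langle v_S,y\rangle$ is asymptotically standard normal for uniform $S$. For $\V_n$ the ordinary central limit theorem applies. In both cases $\hat\nu_y(t)\to e^{-t^2/2}$.

Put $\alpha=2/\sqrt n$ in the case of $\V_n$. We claim that in both cases
\begin{equation}\label{eq:er}
|\hat\nu_y(t)|\le C\exp\Big(-\frac{1-m}{2\alpha^2}\Big),\qquad m:=|\hat\mu_y(\alpha t)|.
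\end{equation}
For $\V_n$ this follows from $\hat\nu_y(t)=\prod_j\cos(\alpha ty_j/2)$ and $|\cos x|\le e^{-(1-\cos2x)/4}$.

For $\V_{n,k}$ we follow \cite{ER} and condition independent Bernoulli variables of mean $p=k/n$ to have sum $k$. That event has probability at least $c\alpha$ by Stirling's formula, so
$$ |\hat\nu_y(t)|\le\frac C\alpha\int_{-\pi}^\pi\prod_j\big|1-p+pe^{i(\theta+\alpha ty_j)}\big|\,d\theta\le\frac C\alpha\int_{-\pi}^\pi e^{-(1-m\cos\theta)/\alpha^2}d\theta. $$
Here we used $|1-p+pe^{ix}|\le e^{-p(1-p)(1-\cos x)}$ and $np(1-p)=\alpha^{-2}$, and shifted $\theta$. The inequality $1-m\cos\theta\ge\frac12(1-m)+\frac14(1-\cos\theta)$ now gives \eqref{eq:er}.

Let $h$ be a probability density with $\hat h$ supported in $[-L,L]$. By \eqref{eq:taylor} and \eqref{eq:er}, $|\hat\nu_y(t)|\le Ce^{-t^2/8}$ for $|t|\le\delta_0/\alpha$. By \eqref{eq:nonlattice} and \eqref{eq:er}, $|\hat\nu_y(t)|\le Ce^{-c\log^2n}$ for $\delta_0/\alpha\le|t|\le L/\sigma$. Hence $\hat h(\sigma t)\hat\nu_y(t)\to e^{-t^2/2}$ in $L^1$. Fourier inversion and Scheff\'e's lemma give \eqref{eq:llt} for this $h$. Such $h$ are dense in $L^1$ among all probability densities, and the map $h\mapsto h_\sigma*\nu_y$ is a contraction in $L^1$, so \eqref{eq:llt} holds in general. \qed

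\section{Proof of Lemma \ref{lem:poisson}}

We compute factorial moments and sort the tuples of vectors by rank, as is done in \cite{BCMN,BK}. The extra work is to allow every $k\ge2$ and to restrict the vectors to a thin slab determined by $y$. In this appendix we set $k=n$ when $\V=\V_n$.

Fix $r\ge1$ and $0<\eta<1/(2r)$. For $q\le r$, call $(v_1,\ldots,v_q)\in\V^q$ \emph{regular} if $|\langle v_i,v_j\rangle|\le\eta$ for $i\ne j$, and the span of the tuple contains no elements of $\V$ other than $\pm v_1,\ldots,\pm v_q$. A regular tuple is linearly independent.

\begin{lemma}\label{lem:geometry}
The following hold for $q\le r$, with constants depending on $r$ and $\eta$.
\begin{enumerate}[(i)]
\item A subspace of dimension $q$ contains at most $2^q$ elements of $\V$.
\item Any $q$ linearly independent elements of $\V$ have Gram determinant at least $ck^{-q-1}$.
\item The proportion of irregular tuples in $\V^q$ is at most $Ce^{-ck}$.
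\item If $\V$ is small and $n$ is large, pairwise disjoint sets $S_1,\ldots,S_q$ give a regular tuple.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is Odlyzko's argument \cite{O}. A vector in the subspace is determined by $q$ suitable coordinates, and each coordinate takes only two values on $\V$.

(ii) For $\V_n$, the entries of the Gram matrix lie in $n^{-1}\mathbb Z$. For $\V_{n,k}$, the Gram matrix is $\alpha^2(B-\frac{k^2}n\one\one^T)$, where $B_{ij}=\#(S_i\cap S_j)$. Its determinant lies in $\alpha^{2q}n^{-1}\mathbb Z$, which suffices if $n\le2qk$. If $n>2qk$, every linear combination $x$ of the $\one_{S_j}$ has at most $n/2$ nonzero coordinates, so $\langle x,\one\rangle^2/n\le|x|^2/2$. The Gram matrix then dominates $\alpha^2B/2$, and $\det B\ge1$.

(iii) for $\V_n$. Outside an event of probability $Ce^{-cn}$, all inner products are at most $\eta$ in absolute value, and all $2^q$ sign patterns occur among the coordinates of the tuple. If then $\sum c_jv_j\in\V_n$, we have $|\sum\pm c_j|=1$ for every choice of signs. So $\sum|c_j|=\sum c_j^2=1$, and exactly one $c_j$ is nonzero.

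(iii) and (iv) for $\V_{n,k}$. We first show that a tuple is regular provided that
\begin{enumerate}[(a)]
\item $|\langle v_{S_i},v_{S_j}\rangle|\le\eta$ for $i\ne j$, and
\item each $S_j$ has an element lying in no other $S_i$, and $\bigcup_jS_j\ne[n]$.
\end{enumerate}
Suppose $v_T=\sum c_jv_{S_j}$. Then $\one_T=c_0\one+\sum c_j\one_{S_j}$, with $c_0=\frac kn(1-\sum c_j)$. By (b), $c_0$ and all $c_0+c_j$ belong to $\{0,1\}$. If $c_0=0$, then $\sum c_j=1$, and $T$ is one of the $S_j$. If $c_0=1$, then some number $\ell\ge1$ of the $c_j$ equal $-1$ and the rest vanish. The corresponding sets are disjoint, and $n=(\ell+1)k$. Disjoint sets have inner product $-k/(n-k)=-1/\ell$, so (a) forces $\ell=1$. Thus $v_T=-v_{S_j}$ for some $j$.

Statement (iv) is now immediate. For (iii) we use Hoeffding's inequality for sampling without replacement \cite{H}: in a sample of size $m$, the number of marked items exceeds its mean by $t$ with probability at most $e^{-2t^2/m}$, and likewise for the lower tail. So (a) fails for a given pair with probability at most $2e^{-\eta^2k/2}$. Also, since $k\le n/2$, a fixed set of size $m$ keeps at least $m/4$ elements after an independent $S_i$ is removed, except with probability $e^{-m/8}$. Applying this repeatedly, starting from $S_j$ or from $[n]$, gives (b) with probability at least $1-Ce^{-ck}$.
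\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:poisson}]
By the total variation hypothesis, we may replace the levels by $x_v:=\langle v,y\rangle+\sigma\langle v,Z\rangle$. Pass to a subsequence along which, almost surely and for almost every $e\in\R$,
\begin{equation}\label{eq:pointwise}
(h_\sigma*\nu_y)(e)\to g(e)\int h\quad\text{for }h=\phi,\ \phi\one_{[-K,K]},\ \one_{[-K,K]}\quad(K\in\mathbb N).
\end{equation}
In the small case we also arrange that $R(y)\le n^{1/10}$ for all large $n$. We now condition on $y$.

\emph{Step 1: two fixed energies.} Fix nonzero $e_1,e_2$ that satisfy \eqref{eq:pointwise}, $g(e_i)>0$ and $|e_1|\ne|e_2|$. We show that the processes $\sum_v\delta_{N(x_v-e_i)}$, $i=1,2$, converge jointly to independent Poisson processes with intensities $g(e_i)$. Let $B_1,B_2$ be finite unions of bounded intervals, and put
$$ W=\sum_{i=1}^2\#\{v:N(x_v-e_i)\in B_i\},\qquad\Lambda=\sum_{i=1}^2g(e_i)|B_i|. $$
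By Kallenberg's criterion \cite[Theorem 4.7]{K}, applied on $\R\times\{1,2\}$, it suffices to prove that $\E W\to\Lambda$ and $\Prob(W=0)\to e^{-\Lambda}$.

Let $D=N\sigma$, so that $D\ge n^{1/5}$ for large $n$. Let $a_{v,i}=(e_i-\langle v,y\rangle)/\sigma$. The pair $(v,i)$ is counted in $W$ exactly when the standard normal variable $\langle v,Z\rangle$ lies in $a_{v,i}+B_i/D$. This has probability $(1+o(1))\phi(a_{v,i})|B_i|/D$, uniformly for $|a_{v,i}|\le\log n$. The other pairs contribute $O(\sigma^{-1}e^{-(\log n)^2/4})=o(1)$ in total. So $\E W\to\Lambda$ by \eqref{eq:pointwise}.

Fix $K$, and let $\A$ be the set of $v$ with $|a_{v,i}|\le K$ for some $i$. For large $n$ this $i$ is unique, and $\A\cap(-\A)=\emptyset$. For $v\in\A$, let $\mathcal E_v$ be the event that the corresponding pair $(v,i)$ is counted in $W$, and let $W_K=\sum_{v\in\A}\one_{\mathcal E_v}$. By \eqref{eq:pointwise},
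$$ cD\le\#\A\le CD,\qquad\E W_K\to\Lambda_K:=\Lambda\int_{-K}^K\phi. $$
Now $W_K\le W$ and $\Lambda_K\to\Lambda$ as $K\to\infty$. It is therefore enough to show that, for each $r$, the $r$th factorial moment of $W_K$ tends to $\Lambda_K^r$.

\emph{Step 2: irregular tuples are rare in $\A$.} Let $\pi_q$ be the proportion of irregular tuples in $\A^q$. We claim that
\begin{equation}\label{eq:rare}
k^{r}\pi_q\to0\qquad(q\le r).
\end{equation}
If $\V$ is large, then $\pi_q\le C\sigma^{-q}e^{-ck}$ by Lemma \ref{lem:geometry}(iii), and $k>\log^2n$ gives the claim.

If $\V$ is small, we count the sets $S$ with $v_S\in\A$ that contain a given index. Once $k-2$ further elements are chosen, the last element $j$ must have $y_j$ in one of two intervals of length $2K\sigma/\alpha\le1/n$. The count is thus at most
$$ 2R(y)\binom{n-1}{k-2}\le CR(y)k^2n^{-2}N. $$
So a given $k$-element set meets a proportion $O(R(y)k^3n^{-2}\sigma^{-1})=O(n^{-1/10})$ of the members of $\A$. Lemma \ref{lem:geometry}(iv) gives $\pi_q=O(n^{-1/10})$, and \eqref{eq:rare} follows.

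\emph{Step 3: factorial moments.} The $r$th factorial moment is the sum of $\Prob(\bigcap_j\mathcal E_{v_j})$ over all $r$-tuples of distinct elements of $\A$.

Consider an irregular tuple of rank $q$, and choose a basis from among its entries. This basis is itself irregular. That is clear if $q=r$. If $q<r$, its span contains a further element of $\A$, which is not the negative of a basis vector because $\A\cap(-\A)=\emptyset$. By Lemma \ref{lem:geometry}(i), each basis arises from $O(1)$ tuples. By Lemma \ref{lem:geometry}(ii), the Gaussian variables $\langle v,Z\rangle$ indexed by the basis have joint density $O(k^{(q+1)/2})$. Hence the irregular tuples contribute at most
$$ C\sum_{q\le r}\pi_q(\#\A)^q\,k^{(q+1)/2}D^{-q}=o(1). $$

For a regular tuple, the variables $\langle v_j,Z\rangle$ have covariance matrix $I+O(\eta)$, and the events $\mathcal E_{v_j}$ confine them to $[-K-1,K+1]$. Therefore
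$$ \Prob\Big(\bigcap_j\mathcal E_{v_j}\Big)=(1+O_{r,K}(\eta))\prod_j\Prob(\mathcal E_{v_j}). $$
The sum of these products over regular tuples is $(\E W_K)^r-O(\pi_r)$. Letting $n\to\infty$ and then $\eta\to0$ proves the convergence claimed in Step 1.

\emph{Step 4: spacings.} Let $\Xi_e=\sum_v\delta_{N(G(x_v)-G(e))}$, and let $\Pi$ be a Poisson process of unit intensity. Since $G$ is monotone and $G'(e_i)=g(e_i)>0$, the pair $(\Xi_{e_1},\Xi_{e_2})$ converges to two independent copies of $\Pi$, for almost every $(e_1,e_2)$ under $g\otimes g$. Let $\Psi$ be a bounded measurable functional that is almost surely continuous at $\Pi$. Computing the first two moments by bounded convergence gives
\begin{equation}\label{eq:quenched}
\int\Psi(\Xi_e)g(e)\,de\to\E\Psi(\Pi)\quad\text{in probability}.
\end{equation}

Let $t_1\le t_2\le\cdots$ be the nonnegative points of a configuration. Take
$$ \Psi=\eps^{-1}\one_{\{t_1\le\eps\}}f(t_2-t_1,\ldots,t_{m+1}-t_m), $$
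with $\Psi=0$ if there are fewer than $m+1$ such points. Under $g$, the variable $NG(e)$ is uniform on $[0,N]$. So \eqref{eq:quenched} becomes
$$ \frac1N\sum_{j=2}^{N-m}\min\{\xi_{j-1}/\eps,1\}\,f(\xi_j,\ldots,\xi_{j+m-1})\to\frac{1-e^{-\eps}}\eps\int_{[0,\infty)^m}f(u)e^{-u_1-\cdots-u_m}du. $$
The case $f=1$ shows that removing the weights $\min\{\xi_{j-1}/\eps,1\}$ changes the left side by at most $(\eps+o(1))\|f\|_\infty$. Letting $\eps\to0$ completes the proof.
\end{proof}

\end{document}
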